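\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SV}{\mathcal{SV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tO}{\tilde{O}}

\title{Private Query Release Beyond Finite Universes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Private multiplicative weights answers exponentially many queries about a sensitive dataset, but the number of rows it needs grows with the size of the data universe $\cX$. When the rows are real vectors it gives no guarantee, and for queries as simple as halfspaces, rounding the data does not help.

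We remove the dependence on the universe for every \emph{semi-algebraic} family of queries. This includes halfspaces, ReLU networks, and all queries computed by short arithmetic programs. Our algorithm answers $k$ adaptively chosen counting queries, or Lipschitz minimization queries that need not be convex, on arbitrary data in $\R^d$. It needs $\tO(\log k)$ rows, times a polynomial in the dimensions and the accuracy. When $\cX$ is finite, we show that $\tO(\log^*|\cX|)$ rows, times such a polynomial, suffice to publish synthetic data for the whole family and to learn any semi-algebraic class properly and agnostically. The dependence on $k$ and on $|\cX|$ is optimal up to lower-order factors.
\end{abstract}

\section{Introduction}

Let $D=(x_1,\dots,x_n)$ be a dataset whose rows come from a universe $\cX$ and describe one individual each. An analyst wants to ask many questions about $D$, choosing each one after seeing the earlier answers. The curator wants the whole conversation to satisfy differential privacy~\cite{DMNS06}. The basic kind of question is a \emph{counting query}, which asks for the average
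\[
q(D)=\frac1n\sum_{i=1}^n q(x_i)
\]
of a function $q:\cX\to[0,1]$. Independent noise answers $k$ such queries from about $\sqrt k$ rows. The private multiplicative weights mechanism of Hardt and Rothblum~\cite{HR10} needs only about $\sqrt{\log|\cX|}\cdot\log k$ rows. Ullman~\cite{Ull15} extended it to queries that ask for the minimizer of a convex loss, and his bounds were improved in~\cite{FGV17}.

These guarantees are vacuous when $\cX=\R^d$. Ullman observed that the data can often be rounded to a grid, and left open how to treat continuous universes directly. Rounding works for queries that are Lipschitz in the data. It fails for the query ``what fraction of the rows lie in this halfspace?'', and for a regression restricted to those rows, because much of the data may lie arbitrarily close to the boundary.

There is also a known obstruction. No private algorithm, given any number of rows, can publish a summary that answers all threshold queries on the real line~\cite{BNSV15}. Bun, Steinke, and Ullman~\cite{BSU17} got around this for thresholds by answering queries interactively, with a method that relies on the order of the line. To our knowledge, no bound polylogarithmic in $k$ was known for adaptively chosen halfspace queries in $\R^d$.

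We show that interaction removes the dependence on the universe for all queries that can be described with polynomial inequalities. Without interaction, the dependence can be reduced to the iterated logarithm.

\subsection{Our Results}

Call a family of queries $\{q_w\}$, indexed by $w\in\R^p$, \emph{semi-algebraic} if $q_w(x)$ is determined by the signs of $\tau$ polynomials in $(w,x)$ of degree $\Delta$. Our bounds depend on $\tau$ and $\Delta$ only through $L=\log(2\tau\Delta)$, so both may be exponentially large. We assume nothing about the scale, precision, or distribution of the data.

\begin{theorem}[See Theorems~\ref{thm:counting} and~\ref{thm:min}]\label{thm:intro1}
For every semi-algebraic family on $\R^d$, there is an $(\eps,\delta)$-differentially private algorithm that answers $k$ adaptively chosen queries to within $\alpha$, given
\[
n=\tO\big(\poly(d,p,L,1/\alpha)\cdot \log k\,/\,\eps\big)
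\]
rows. The same holds for minimization queries over a bounded parameter domain whose losses are semi-algebraic and Lipschitz in the parameter, whether or not they are convex.
\end{theorem}

\begin{theorem}[See Theorems~\ref{thm:synthetic} and~\ref{thm:learning}]\label{thm:intro2}
Suppose the rows lie in a known finite set $\cX\subset\R^d$. For every semi-algebraic family, there is an $(\eps,\delta)$-differentially private algorithm that outputs a synthetic dataset with error $\alpha$ on every query, given
\[
n=\tO\big(\poly(d,p,L,1/\alpha)\cdot \log^*|\cX|\,/\,\eps\big)
\]
rows. Every semi-algebraic concept class has a proper agnostic private learner with a sample bound of the same form.
\end{theorem}

Both results come from general theorems about optimization. Suppose models $h\in\R^m$ are ranked by a low-sensitivity score with semi-algebraic sublevel sets. It may be impossible to publish a nearly optimal model privately. Theorem~\ref{thm:online} says that one can nevertheless privately answer exponentially many adaptive questions of the form ``is $f(h)>0$?'', where $f$ is a polynomial, so that all the answers agree with a single nearly optimal model.

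\begin{table}[t]
\centering\small
\begin{tabular}{|l|c|c|c|}
\hline
Task & Previous general bound & This work & Lower bound\\
\hline
$k$ adaptive counting queries & $\tO(\min\{\sqrt k,\sqrt{\log|\cX|}\log k\})$ & $\tO(\log k)$ & $\Omega(\log k)$\\
$k$ adaptive minimization queries & $\tO(\min\{\sqrt k,\sqrt{\log|\cX|}\log k\})$ & $\tO(\log k)$ & \\
Synthetic data & $\poly(\log|\cX|)$ & $\tO(\log^*|\cX|)$ & $\Omega(\log^*|\cX|)$\\
Agnostic learning & $O(\log|\cX|)$ & $\tO(\log^*|\cX|)$ & $\Omega(\log^*|\cX|)$\\
\hline
\end{tabular}
\caption{Rows needed for semi-algebraic families, showing only the dependence on $k$ and $|\cX|$. Better bounds were known in special cases, which are discussed in the text.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} compares these bounds with earlier ones. The lower bounds hold already for thresholds on the line, with $\delta$ inverse polynomial in $n$; see~\cite{CLNSS24} for $\log k$ and~\cite{BNSV15,ALMM19} for $\log^*|\cX|$. A polynomial dependence on $d$ is also necessary, and with no restriction on the queries about $\sqrt k$ rows are needed~\cite{BUV14}. The degrees of our polynomials are large and we do not claim that they are optimal. Our algorithms are not computationally efficient.

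\subsection{Techniques}

We start from the approach of Blum, Ligett, and Roth~\cite{BLR08}. A model $h$ is a small synthetic dataset, and its score is its largest error on any query. Over a finite universe one can pick a good model with the exponential mechanism. Over $\R^d$ we never pick one. We keep a public set $V$ of models that agree with our answers, and we make sure that $V$ still contains a nearly optimal model.

A question ``is $f(h)>0$?'' splits $V$ in two. If only one side contains a nearly optimal model, then all neighboring datasets lead to the same answer, and giving that answer costs no privacy. This observation goes back to~\cite{BSU17}. The task is to bound the number of \emph{costly} questions, for which both sides contain a nearly optimal model.

Yan~\cite{Yan26} uses two ways of making progress on costly questions in the related problem of private prediction. The first is to keep a random side. If the questions are fixed in advance, this halves the expected number of possible answer sequences. It fails against an adaptive analyst, who can run a binary search for as long as she likes. The second is to restrict to the boundary between the two sides, which lowers the dimension. This works for halfspace prediction, where convexity puts a good model on the boundary. In our setting the set of good models is not convex and need not be connected.

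The new step is to measure progress by the \emph{connected components} of the set $G$ of nearly optimal models. These depend on the data and not on the analyst's future questions. For each question, we privately test whether the hypersurface $f=0$ meets $G$ inside $V$.
\begin{itemize}
\item If it does, we move onto the hypersurface. This lowers the dimension, so it happens at most $m$ times.
\item If it does not, the question cuts no surviving component. Keeping a random side then discards each component with probability $1/2$, however the question was chosen.
\end{itemize}
Real algebraic geometry bounds the number of components by the exponential of a polynomial, so only polynomially many questions are costly. The components appear only in the analysis, and nothing about them is released.

To publish a model when $\cX$ is finite, the algorithm plays the analyst itself and asks only costly questions. It fixes one coordinate at a time, as in~\cite{BMNS19}. It finds each question as a private interior point of the optimizers of several subsamples, as in~\cite{NTY25}. Those papers treat quasi-concave objectives, for which the interior point is itself a good value. For us it may be a bad value, but then it separates components, and the same coin flip makes progress.

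\subsection{Connection to Private Learning and Prediction}

Private learning requires finite Littlestone dimension~\cite{ALMM19}, so geometric classes are usually studied over a finite domain $\cX$. The generic learner of~\cite{KLNRS11} then needs a number of examples proportional to $\log|\cX|$. Bounds in terms of Littlestone dimension~\cite{GGKM21} are also polynomial in $\log|\cX|$ on a grid. The dependence has been reduced to $\log^*|\cX|$ for thresholds~\cite{CLNSS23} and for halfspaces~\cite{BMNS19,NTY25,KT26}, and these results extend to Boolean combinations of such concepts~\cite{ABMS20}.

It was conjectured that a log-star bound holds for every class of bounded VC dimension. Stemmer and Tsfadia~\cite{ST26} recently refuted this, already in VC dimension two. Theorem~\ref{thm:intro2} shows that a log-star bound does hold for every semi-algebraic class, with the description size in place of the VC dimension. For halfspaces, the specialized learners have a better dependence on $d$ than ours.

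In private prediction~\cite{DF18}, the curator labels a stream of points without publishing a classifier. Yan~\cite{Yan26} obtains a polylogarithmic dependence on the length of the stream for all VC classes when the points are fixed in advance, and for halfspaces when they are adaptive. Theorem~\ref{thm:prediction} handles adaptive points for all semi-algebraic classes, in the agnostic setting.

\section{Preliminaries}

Throughout, $\alpha,\eps\in(0,1]$, $\beta,\delta\in(0,1/2]$, $k\ge2$, and $\log$ is to base $2$. The notation $\tO$ hides factors polylogarithmic in its argument and in $1/\beta$ and $1/\delta$. In particular, we record a requirement $n\ge A\cdot\mathrm{polylog}(n)$ as $n\ge\tO(A)$.

\subsection{Datasets and Differential Privacy}

Two datasets in $\cX^n$ are \emph{adjacent} if they differ in one row. A real function of the dataset is \emph{$\eta$-sensitive} if its values on adjacent datasets differ by at most $\eta$.

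\begin{definition}[\cite{DMNS06}]
An algorithm $\cA$ is \emph{$(\eps,\delta)$-differentially private} if for all adjacent $D,D'$ and all events $E$,
\[
\Pr[\cA(D)\in E]\le e^\eps\Pr[\cA(D')\in E]+\delta .
\]
For an interactive algorithm, we require this of the transcript with every analyst.
\end{definition}

We use advanced composition~\cite{DRV10}. Running $T$ adaptively chosen algorithms, each private with parameters $\big(\eps/\sqrt{8T\ln(2/\delta)},\ \delta/2T\big)$, is $(\eps,\delta)$-differentially private.

\subsection{Semi-Algebraic Queries}

Signs take values in $\{-,0,+\}$.

\begin{definition}
A family $\cQ=\{q_w:\R^d\to[0,1]\}_{w\in\R^p}$ has \emph{complexity $(p,\tau,\Delta)$} if $q_w(x)$ is a fixed function of the signs of $\tau$ polynomials $P_i(w,x)$, each of degree at most $\Delta$ in $w$ and at most $\Delta$ in $x$. We write $L=\log(2\tau\Delta)$. For datasets $D,D'$ of any sizes, let
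\[
\|D-D'\|_\cQ=\sup_w|q_w(D)-q_w(D')|.
\]
\end{definition}

Here are three examples.
\begin{itemize}
\item Halfspaces have complexity $(d+1,1,1)$.
\item The sign of a ReLU network with $p$ weights has $L=O(p)$. For each of the at most $2^p$ activation patterns, the input to each unit is a polynomial of degree at most $p$. The signs of all these polynomials determine the true pattern and the output.
\item Consider all loop-free programs with $t$ instructions that add, subtract, multiply, or branch on a sign, use arbitrary real constants, and output a bit (compare~\cite{GJ95}). There are $(d+t)^{O(t)}$ programs up to the choice of constants. Each has at most $2^t$ paths, with tests of degree at most $2^t$. One extra parameter selects the program. So they form a single family with $p=O(t)$ and $L=O(t\log(d+t))$.
\end{itemize}

We need three standard facts. Say that $A\subseteq\R^m$ is \emph{$(S,\Delta)$-simple} if membership in $A$ is determined by the signs of at most $S$ real polynomials of degree at most $\Delta$, where $S,\Delta\ge1$. The letter $c$ denotes an absolute constant.

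\begin{fact}[{\cite[Chapter 7]{BPR06}}]\label{fact:components}
For $S$ real polynomials of degree at most $\Delta$ on $\R^m$, the level sets of the vector of signs have at most $(cS\Delta)^m$ connected components in total. In particular, this bounds the number of sign vectors that occur, and the number of components of an $(S,\Delta)$-simple set.
\end{fact}

\begin{fact}[Quantifier elimination {\cite{Ren92}, \cite[Chapter 14]{BPR06}}]\label{fact:qe}
If $A\subseteq\R^m\times\R^p$ is $(S,\Delta)$-simple, then its projection to $\R^m$ is $\big((2S\Delta)^{cmp},(2S\Delta)^{cp}\big)$-simple.
\end{fact}

\begin{fact}[\cite{Hei83}]\label{fact:bezout}
Let $Y\subseteq\C^m$ be an irreducible variety.
\begin{enumerate}
\item If $f$ has degree at most $\Delta$ and does not vanish identically on $Y$, then the irreducible components of $Y\cap\{f=0\}$ have dimension $\dim Y-1$, and their degrees sum to at most $\Delta\deg Y$.
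\item $Y$ is the common zero set of finitely many polynomials of degree at most $\deg Y$.
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem:sample}
Let $\cQ$ have complexity $(p,\tau,\Delta)$. Let $D'$ consist of $n'$ rows drawn uniformly from a dataset $D$ of size $n$, with or without replacement. If
\[
n'\ge\gamma^{-2}\big(p\ln(cn\tau\Delta)+\ln(2/\beta)\big),
\]
then $\|D-D'\|_\cQ\le\gamma$ with probability at least $1-\beta$.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:components}, the vector $(q_w(x_i))_{i\le n}$ takes at most $(cn\tau\Delta)^p$ values. Apply Hoeffding's inequality, which holds for both kinds of sampling, to each of them.
\end{proof}

\subsection{Scores and Accuracy}

A \emph{score} assigns a number $s_D(h)\in[0,1]$ to each dataset $D$ and \emph{model} $h\in\R^m$. Lower is better.

\begin{definition}
A score is \emph{$(M,\Delta)$-tame} on datasets of size $n$ if $s_D(h)$ is $(1/n)$-sensitive for every $h$, and every sublevel set $\{h:s_D(h)\le u\}$ is $(M,\Delta)$-simple.
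\end{definition}

The \emph{excess} of a nonempty set $V\subseteq\R^m$ is
\[
e_D(V)=\inf_{h\in V}s_D(h)-\inf_{h\in\R^m}s_D(h).
\]
We put $e_D(\emptyset)=1$ and $e_D(h)=e_D(\{h\})$. For a tame score and fixed $V$, the excess is $(2/n)$-sensitive. The excess of a union of two sets is the smaller of their excesses.

The analyst interacts with the algorithm in $k$ consecutive \emph{sessions}. In each session she asks at most $b$ \emph{questions}. A question is a real polynomial $f$ on $\R^m$ of degree at most $\Delta$, and its answer is a bit. She may choose each question based on everything she has seen. A model $h$ \emph{explains} a session if every question $f$ in that session received the answer $\mathbf 1[f(h)>0]$.

\begin{definition}
The algorithm is \emph{$(\alpha,\beta)$-accurate} if, for every dataset $D$ and every analyst, with probability at least $1-\beta$ it answers all questions and each session is explained by some model $h$ with $e_D(h)\le\alpha$.
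\end{definition}

With $k=1$ session, a single model explains all the answers. (This is the one place where we allow $k=1$.) Allowing several sessions will give a better dependence on the number of counting queries.

\section{Online Private Optimization over a Continuum}\label{sec:online}

\subsection{The Sparse Vector Algorithm}

We use the following standard tool as a black box. A \emph{test} is a pair $(g,u)$, where $g$ is a $(2/n)$-sensitive function of the dataset and $u\in\R$. The answer $\top$ is \emph{correct} if $g(D)<u+\gamma$, and the answer $\bot$ is \emph{correct} if $g(D)>u$.

\begin{theorem}[{See~\cite[Section 3.6]{DR14}}]\label{thm:sv}
There is an $(\eps,\delta)$-differentially private algorithm $\SV(T,N,\gamma,\eps,\delta)$ that answers up to $N$ adaptively chosen tests, halting after $T$ answers of $\top$. For an absolute constant $C$, all its answers are correct with probability at least $1-\beta$ provided that
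\[
n\ge \frac{C\sqrt{T\log(1/\delta)}\,\log(NT/\beta)}{\eps\gamma}.
\]
\end{theorem}

\subsection{The Algorithm}

Let $Z\subseteq\C^m$ be an algebraic set and $f$ a polynomial. Define $Z^f$ to be the union of $Y\cap\{f=0\}$ over those irreducible components $Y$ of $Z$ on which $f$ does not vanish identically. The next two lemmas are all the geometry that we need.

\begin{lemma}\label{lem:descent}
Start from $Z=\C^m$ and repeatedly replace $Z$ by a nonempty set $Z^f$, where $\deg f\le\Delta$. This can be done at most $m$ times, and $Z\cap\R^m$ is always $(1,2\Delta^m)$-simple.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:bezout}(1) and induction, after $r$ steps every component of $Z$ has dimension $m-r$, and the degrees of the components sum to at most $\Delta^r$. So $r\le m$. For each component $Y$, take the polynomials $g$ from Fact~\ref{fact:bezout}(2). On $\R^m$, the sum $\sum_g|g|^2$ is a real polynomial of degree at most $2\deg Y$ with zero set $Y\cap\R^m$. The product of these polynomials over all $Y$ defines $Z\cap\R^m$.
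\end{proof}

\begin{lemma}\label{lem:nocut}
Let $f$ be a real polynomial and let $A\subseteq Z\cap\R^m$ be connected and disjoint from $Z^f$. Then $\mathbf 1[f>0]$ is constant on $A$.
\end{lemma}
\begin{proof}
Let $Z'$ be the union of the components of $Z$ on which $f$ does not vanish identically. Every point of $Z$ with $f>0$ lies in $Z'$, and no point of $A\cap Z'$ has $f=0$. Hence
\[
A\cap\{f>0\}=A\cap Z'\cap\{f\ge0\}.
\]
The left side is open in $A$ and the right side is closed in $A$. So this set is empty or all of $A$.
\end{proof}

Fix an $(M,\Delta)$-tame score. Let $R$ be the least positive integer such that, with
\begin{equation}\label{eq:params}
T=(m+1)R \qquad\text{and}\qquad K=(8cMTb\Delta^m)^m,
\end{equation}
we have $(m+1)K2^{-R}\le\beta/2$. Then
\begin{equation}\label{eq:T}
T=O\big(m^2\log(2mMb/\beta)+m^3\log\Delta\big).
\end{equation}

The algorithm is in Figure~\ref{fig:online}. It keeps two sets of models $V\subseteq U\subseteq Z\cap\R^m$. The set $V$ records every answer in the current session. The set $U$ carries over between sessions and changes only when $\SV$ answers $\top$. The \emph{level} $\lambda$ bounds the excess of $V$, and the \emph{ceiling} $\mu$ bounds $\lambda$ during the current phase.

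\begin{figure}[ht]
\begin{framed}
Let $\gamma=\alpha/4T$ and start $\SV=\SV(2T,\,2kb,\,\gamma,\,\eps,\,\delta/2)$ on $D$.

Let $Z=\C^m$, $U=\R^m$, $\lambda=\gamma$, and $\mu=\lambda+2R\gamma$. The first phase begins.

\smallskip
At the start of each session, set $V\gets U$.

\smallskip
On question $f$, let $V^1=V\cap\{f>0\}$ and $V^0=V\cap\{f\le0\}$. Take the first step that applies.
\begin{description}
\item[Descend.] If $Z^f\ne\emptyset$ and $\SV$ answers $\top$ to the test $\big(e_D(V\cap Z^f),\ \mu\big)$:\\
Answer $0$. Set $U,V\gets V\cap Z^f$ and then $Z\gets Z^f$.\\
Set $\lambda\gets\mu+\gamma$ and then $\mu\gets\lambda+2R\gamma$. A new phase begins.
\item[Flip.] If $\SV$ answers $\top$ to the test $\big(\max\{e_D(V^0),e_D(V^1)\},\ \lambda+\gamma\big)$:\\
Answer a uniformly random bit $a$. Set $U,V\gets V^a$ and $\lambda\gets\lambda+2\gamma$.\\
If this was the $R$-th flip of the phase, abort.
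\item[Follow.] Answer the bit $a$ that minimizes $e_D(V^a)$, breaking ties toward $0$.\\
Set $V\gets V^a$.
\end{description}
\end{framed}
\caption{Answering questions about a nearly optimal model.}
\label{fig:online}
\end{figure}

\begin{theorem}\label{thm:online}
For every $(M,\Delta)$-tame score, over any universe, the algorithm in Figure~\ref{fig:online} is $(\eps,\delta)$-differentially private and $(\alpha,\beta)$-accurate provided that
\[
n\ge \frac{C'\,T^{3/2}\sqrt{\log(1/\delta)}\,\log\big(kbT/(\beta\delta)\big)}{\eps\alpha}.
\]
Here $T$ satisfies~\eqref{eq:T} and $C'$ is an absolute constant.
\end{theorem}

By Lemma~\ref{lem:descent} there are at most $m$ descents, and so at most $m+1$ phases. Hence $\SV$ answers $\top$ at most $m+T<2T$ times and never halts. We choose $C'$ so that $\gamma\ge4/n$ and so that, by Theorem~\ref{thm:sv}, $\SV$ makes an error with probability at most $\min\{\beta,\delta\}/2$.

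\subsection{Accuracy Analysis}

We first show that the answers are good for as long as the algorithm runs. Then we show that it is unlikely to abort.

\begin{claim}\label{clm:level}
As long as $\SV$ has made no error, we have $e_D(V)<\lambda\le\mu<\alpha$, and every $h\in V$ explains the current session.
\end{claim}
\begin{proof}
After $r$ descents, $\mu=(r+1)(2R+1)\gamma\le3T\gamma<\alpha$. A phase starts with $\lambda=\mu-2R\gamma$ and has at most $R$ flips, so $\lambda\le\mu$.

Initially $e_D(V)=0<\lambda$. Each step preserves the inequality $e_D(V)<\lambda$:
\begin{itemize}
\item Starting a session enlarges $V$, which cannot increase its excess.
\item In a descent, correctness of $\top$ gives $e_D(V\cap Z^f)<\mu+\gamma$.
\item In a flip, correctness of $\top$ gives $e_D(V^a)<\lambda+2\gamma$ for both values of $a$.
\item A follow step keeps the excess unchanged, since $e_D(V)=\min_a e_D(V^a)$.
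\end{itemize}
Finally, each step keeps only models that agree with its answer. For a descent this holds because $f$ vanishes on $Z^f$.
\end{proof}

Since $\lambda<1$, the claim implies that $V$ contains a model of excess less than $\lambda$. So, unless $\SV$ errs or the algorithm aborts, each session is explained by a model of excess at most $\alpha$.

Now fix a phase and condition on the history up to its start. Let $G=\{h:e_D(h)\le\mu\}$. Let $\cC$ be the set of connected components of $U\cap G$ at the start of the phase.

\begin{claim}\label{clm:count}
$|\cC|\le K$.
\end{claim}
\begin{proof}
The set $U$ has been updated fewer than $2T$ times. Each update adds at most $b$ conditions of the form $f>0$ or $f\le0$, and may shrink $Z$. So $U$ is the intersection of the current $Z\cap\R^m$ with at most $2Tb$ such conditions. The set $G$ is a sublevel set of $s_D$. By Lemma~\ref{lem:descent}, $U\cap G$ is $(M+2Tb+1,\,2\Delta^m)$-simple. Now apply Fact~\ref{fact:components} and $M+2Tb+1\le4MTb$.
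\end{proof}

The next claim is the key step. It says that the analyst cannot create new components during a phase.

\begin{claim}\label{clm:union}
Throughout the phase, as long as $\SV$ has made no error, both $U\cap G$ and $V\cap G$ are unions of members of $\cC$.
\end{claim}
\begin{proof}
This is true at the start of the phase, when $V=U$. It is preserved when either set is copied to the other. Consider a question $f$ that does not cause a descent. Either $Z^f$ is empty, or $\SV$ correctly reported that $e_D(V\cap Z^f)>\mu$. In both cases $V\cap G$ is disjoint from $Z^f$. By Lemma~\ref{lem:nocut}, each member of $\cC$ contained in $V$ lies entirely in $V^0$ or entirely in $V^1$. So $V^0\cap G$ and $V^1\cap G$ are unions of members of $\cC$.
\end{proof}

\begin{claim}\label{clm:abort}
The probability that the algorithm aborts in this phase, with no earlier error by $\SV$, is at most $K2^{-R}$.
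\end{claim}
\begin{proof}
Suppose this happens. By Claim~\ref{clm:level}, $U\cap G$ is nonempty after the $R$-th flip. By Claim~\ref{clm:union}, it contains some $A\in\cC$. Since $U$ only shrinks, $A$ was contained in $U$ after each of the $R$ flips.

Now fix $A\in\cC$. At each flip, the disjoint sets $V^0$ and $V^1$ are determined before the coin is tossed, and at most one of them contains $A$. So, conditioned on the past, $A$ is contained in the new $U$ with probability at most $1/2$. Thus $A$ survives $R$ flips with probability at most $2^{-R}$. A union bound and Claim~\ref{clm:count} finish the proof.
\end{proof}

Summing over the phases, the algorithm fails with probability at most $\beta/2+(m+1)K2^{-R}\le\beta$. This proves the accuracy part of Theorem~\ref{thm:online}.

\subsection{Privacy Analysis}

The algorithm reads the data through $\SV$ and, without noise, in follow steps. Let $\cA(D,D')$ be the transcript of the variant that gives $D$ to $\SV$ but uses $e_{D'}$ in follow steps. The real transcript is $\cA(D,D)$. Fix an analyst and adjacent datasets $D,D'$.

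\begin{claim}\label{clm:stable}
$\cA(D,D)$ and $\cA(D,D')$ are within total variation distance $\delta/2$.
\end{claim}
\begin{proof}
Run both with the same randomness, and suppose that $\SV$ makes no error in the first run. This has probability at least $1-\delta/2$. We show that the runs then agree.

They can first differ only at a follow step. There, Claim~\ref{clm:level} gives a bit $a$ with $e_D(V^a)<\lambda$. Since $\SV$ correctly answered $\bot$ to the flip test, $e_D(V^{1-a})>\lambda+\gamma$. The excess is $(2/n)$-sensitive and $\gamma\ge4/n$, so $e_{D'}(V^a)<e_{D'}(V^{1-a})$. Both runs therefore answer $a$.
\end{proof}

With $D'$ held fixed, $\cA(\cdot,D')$ reads its first argument only through $\SV$. Each test is $(2/n)$-sensitive, and is chosen using only earlier outputs of $\SV$, the fixed dataset $D'$, and independent randomness. So $\cA(\cdot,D')$ is $(\eps,\delta/2)$-differentially private. For every event $E$,
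\[
\Pr[\cA(D,D)\in E]\le\Pr[\cA(D,D')\in E]+\delta/2\le e^\eps\Pr[\cA(D',D')\in E]+\delta .
\]
This completes the proof of Theorem~\ref{thm:online}.

\section{Publishing a Model over a Finite Universe}\label{sec:offline}

We now assume that $\cX\subset\R^d$ is finite, with $|\cX|\ge2$, and output a model explicitly. We say that a score is \emph{controlled by} a family $\cQ$ if
\[
|s_D(h)-s_{D'}(h)|\le\|D-D'\|_\cQ
\]
for all $h$ and all datasets $D,D'$, of any sizes.

\begin{theorem}\label{thm:offline}
Let $s$ be an $(M,\Delta')$-tame score on $\R^m$, controlled by a family of complexity $(p,\tau,\Delta)$. Put $R=\lceil\log(4m(cM\Delta')^m/\beta)\rceil$ and $T=mR$. There is an $(\eps,\delta)$-differentially private algorithm that, with probability at least $1-\beta$, outputs a model $h$ with $e_D(h)\le\alpha$, provided that
\[
n\ge\tO\left(\frac{pL\,T^{5/2}\log^*|\cX|}{\eps\alpha^2}\right).
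\]
\end{theorem}

\subsection{The Algorithm}

We use one more black box.

\begin{theorem}[Interior point~\cite{CLNSS23}]\label{thm:ip}
For every finite ordered set $W$, there is an $(\eps,\delta)$-differentially private algorithm that takes $B=\tO(\log^*|W|/\eps)$ elements of $W$ and outputs an element of $W$. With probability at least $1-\beta$, the output lies between the smallest and the largest input, inclusive.
\end{theorem}

Let
\[
\gamma=\frac{\alpha}{4T},\qquad \eps_0=\frac{\eps}{\sqrt{16T\ln(2/\delta)}},\qquad \delta_0=\frac{\delta}{4T}.
\]
Let $B$ suffice for Theorem~\ref{thm:ip} with parameters $(\eps_0,\delta_0)$, failure probability $\beta/4T$, and $|W|\le|\cX|^n$. Since $\log^*(|\cX|^n)\le\log^*|\cX|+\log^*n+O(1)$, we can take $B=\tO(\sqrt T\log^*|\cX|/\eps)$, up to factors polylogarithmic in $n$. Let $n'$ suffice for Lemma~\ref{lem:sample} with error $\gamma/2$ and failure probability $\beta/4n$. The bound on $n$ in Theorem~\ref{thm:offline} ensures that
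\[
n\ge Bn' \qquad\text{and}\qquad n\ge\frac{4\ln(4T/\beta)}{\eps_0\gamma}.
\]

Fix a deterministic rule that takes a dataset $D'\in\cX^{n'}$ and a nonempty set $V$ of models, and returns a model $h(D',V)\in V$ whose score on $D'$ is at most $\inf_V s_{D'}+\gamma$. The algorithm is in Figure~\ref{fig:offline}.

\begin{figure}[ht]
\begin{framed}
Choose disjoint blocks $D_1,\dots,D_B$ of $n'$ rows each, uniformly at random from $D$.

Let $V=\R^m$ and $\lambda=\gamma$.

\smallskip
For $r=1,\dots,m$, set $\mu\gets\lambda+2R\gamma$ and repeat:
\begin{enumerate}
\item Let $W=\{h(D',V)_r:D'\in\cX^{n'}\}$. Let $t$ be a private interior point, over $W$, of the numbers $h(D_1,V)_r,\dots,h(D_B,V)_r$.
\item If $e_D(V\cap\{h_r=t\})+\mathrm{Lap}(2/\eps_0n)\le\mu+\gamma/2$, set $V\gets V\cap\{h_r=t\}$ and $\lambda\gets\mu+\gamma$, and go to the next value of $r$.
\item Otherwise, flip a fair coin to replace $V$ by $V\cap\{h_r<t\}$ or $V\cap\{h_r>t\}$. Set $\lambda\gets\lambda+2\gamma$. If this was the $R$-th flip for this $r$, abort.
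\end{enumerate}
Output the unique point of $V$.
\end{framed}
\caption{Publishing a nearly optimal model.}
\label{fig:offline}
\end{figure}

During phase $r$, the set $V$ fixes the first $r-1$ coordinates and confines $h_r$ to an open interval. The point $t$ always lies in that interval, so $V$ is never empty.

\subsection{Proof of Theorem~\ref{thm:offline}}

\paragraph{Privacy.} Fix the positions of the rows in each block. The set $W$ depends only on earlier private outputs. Changing one row changes at most one input to each interior point call. There are at most $T$ such calls and at most $T$ Laplace tests, and each is $(\eps_0,\delta_0)$-differentially private. Advanced composition gives $(\eps,\delta)$-differential privacy.

\paragraph{Accuracy.} Call a run \emph{good} if the following three conditions hold.
\begin{itemize}
\item $\|D-D_i\|_\cQ\le\gamma/2$ for every block $D_i$.
\item Every interior point call succeeds.
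\item Every Laplace variable has absolute value less than $\gamma/2$.
\end{itemize}
Each condition fails with probability at most $\beta/4$.

We claim that $e_D(V)<\lambda$ throughout a good run. This holds initially, and the test in Step~2 preserves it. Suppose Step~3 is reached. Then
\begin{equation}\label{eq:miss}
e_D(V\cap\{h_r=t\})>\mu .
\end{equation}
For each block, the model $h^i=h(D_i,V)$ satisfies
\[
s_D(h^i)\le s_{D_i}(h^i)+\gamma/2\le\inf_V s_{D_i}+3\gamma/2\le\inf_V s_D+2\gamma .
\]
So $e_D(h^i)<\lambda+2\gamma\le\mu$, where the last inequality holds because fewer than $R$ flips have been made in this phase. By~\eqref{eq:miss}, no $h^i$ has $r$-th coordinate $t$. Since $t$ is an interior point, some $h^i$ lies strictly on each side of it. Both outcomes of the coin therefore preserve the claim.

If a good run does not abort, its output has excess less than $\gamma+m(2R+1)\gamma\le\alpha$.

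It remains to bound the probability of aborting. Fix a phase, let $G=\{h:e_D(h)\le\mu\}$, and let $\cC$ be the set of components of $V\cap G$ at the start of the phase. At that time $V$ is an affine subspace, so $|\cC|\le(cM\Delta')^m$ by Fact~\ref{fact:components}. In a good run, \eqref{eq:miss} shows that each member of $\cC$ contained in $V$ lies strictly on one side of $h_r=t$. So $V\cap G$ remains a union of members of $\cC$. It is nonempty because $e_D(V)<\lambda\le\mu$.

Thus a good run can abort in this phase only if some member of $\cC$ survives $R$ flips. As in Claim~\ref{clm:abort}, this has probability at most $(cM\Delta')^m2^{-R}\le\beta/4m$. Summing over the $m$ phases completes the proof. \qed

\section{Applications of Theorems~\ref{thm:online} and~\ref{thm:offline}}

All the algorithms in this section are $(\eps,\delta)$-differentially private and meet their guarantees with probability at least $1-\beta$.

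\subsection{Counting Queries}

Let $\cQ$ have complexity $(p,\tau,\Delta)$, and put
\[
\hat n=\big\lceil4\alpha^{-2}\big(p\ln(cn\tau\Delta)+\ln4\big)\big\rceil,\qquad m=d\hat n .
\]
We view a model $h=(z_1,\dots,z_{\hat n})\in\R^m$ as a dataset, and give it the score $s_D(h)=\|h-D\|_\cQ$.

\begin{lemma}\label{lem:score}
This score is controlled by $\cQ$, and $\inf_h s_D(h)\le\alpha/2$. It is $(M,\Delta')$-tame for some $\Delta'\ge\Delta$, with
\[
\log M=O(mpL'),\qquad \log\Delta'=O(pL'),\qquad L'=\log\big(2(n+\hat n)\tau\Delta\big).
\]
\end{lemma}
\begin{proof}
Control is the triangle inequality, and it implies $(1/n)$-sensitivity. The bound on the infimum follows from Lemma~\ref{lem:sample}. The set
\[
\{(h,w):|q_w(h)-q_w(D)|>u\}
\]
is determined by the signs of the polynomials $P_i(w,z_l)$ and $P_i(w,x_j)$. So it is $((n+\hat n)\tau,\,2\Delta)$-simple. Its projection is the complement of $\{h:s_D(h)\le u\}$, and Fact~\ref{fact:qe} applies.
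\end{proof}

\begin{theorem}\label{thm:counting}
There is an algorithm that answers $k$ adaptively chosen queries from $\cQ$, each to within $\alpha$, on any dataset in $(\R^d)^n$ with
\[
n\ge\tO\left(\frac{d^{4.5}\,p^{6}\,L^{6}\,(\log k+L)}{\eps\,\alpha^{10}}\right).
\]
\end{theorem}
\begin{proof}
Run the algorithm of Theorem~\ref{thm:online} on the score above, with accuracy $\alpha/2$. For each query $q_w$, open a session and ask the $b=2\hat n\tau$ questions $\pm P_i(w,z_l)$. The answers determine $q_w(h)$ for any model $h$ that explains the session, and we report that value. Some such model has $s_D(h)\le\alpha/2+\alpha/2$, so the error is at most $\alpha$. Substituting Lemma~\ref{lem:score} into~\eqref{eq:T} gives $T=\tO(m^3pL)=\tO(d^3p^4L^4/\alpha^6)$, up to factors polylogarithmic in $n$.
\end{proof}

\begin{theorem}\label{thm:synthetic}
For finite $\cX\subset\R^d$, there is an algorithm that takes $D\in\cX^n$ and outputs a dataset $\hat D$ with $\|D-\hat D\|_\cQ\le\alpha$, provided that
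\[
n\ge\tO\big(\poly(d,p,L,1/\alpha)\log^*|\cX|/\eps\big).
\]
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:offline} to the same score with accuracy $\alpha/2$. Here too $T=\tO(m^3pL)$.
\end{proof}

The rows of $\hat D$ lie in $\R^d$. If rows in $\cX$ are wanted, replace $\hat D$ by a closest dataset in $\cX^n$. This at most doubles the error.

\subsection{Minimization Queries}

Let $\ell_v(\theta;x)$ be a family of losses with $v,\theta\in\R^p$, such that the set
\[
\{(v,\theta,\theta',x,u):\ell_v(\theta;x)-\ell_v(\theta';x)>u\}
\]
is $(\tau,\Delta)$-simple. A \emph{minimization query} consists of $v$ and a nonempty subset $\Theta$ of the unit ball, on which $\ell_v(\cdot\,;x)$ is $1$-Lipschitz for all $x\in\cX$. An answer $\hat\theta\in\Theta$ has error at most $\alpha$ if its average loss on $D$ is within $\alpha$ of the infimum over $\Theta$. These are the Lipschitz, bounded queries of~\cite{Ull15}, except that the losses are semi-algebraic and need not be convex.

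One example is robust regression on a subpopulation chosen by the analyst,
\[
\ell_v(\theta;(x,y))=\mathbf 1[\langle v,x\rangle>0]\cdot|\langle\theta,x\rangle-y|,
\]
where $\|x\|_2\le1$ and $y$ is any real number.

\begin{theorem}\label{thm:min}
There is an algorithm that answers $k$ adaptively chosen minimization queries with error at most $\alpha$, over any universe $\cX\subseteq\R^d$, provided that
\[
n\ge\tO\big(\poly(d,p,L,1/\alpha)\log k/\eps\big).
\]
\end{theorem}
\begin{proof}
Let $J=\lceil32/\alpha\rceil$ and define
\[
q_{v,\theta,\theta'}(x)=\frac1J\,\#\big\{i\in\{1,\dots,J\}:\ \ell_v(\theta;x)-\ell_v(\theta';x)>-2+4i/J\big\}.
\]
This family has complexity $(3p,J\tau,\Delta)$. For $\theta,\theta'\in\Theta$ and $x\in\cX$, the difference of the losses lies in $[-2,2]$. So it is within $4/J\le\alpha/8$ of $4q_{v,\theta,\theta'}(x)-2$.

Given a query, fix $\theta'\in\Theta$ and an $(\alpha/2)$-net of $\Theta$ with at most $(5/\alpha)^p$ points. For each $\theta$ in the net, estimate $q_{v,\theta,\theta'}(D)$ to within $\alpha/32$ using Theorem~\ref{thm:counting}. This gives the average loss of $\theta$, relative to that of $\theta'$, to within $\alpha/4$. Return the net point with the smallest estimate. Its error is at most $\alpha/2+2\cdot\alpha/4=\alpha$. In total we ask at most $k(5/\alpha)^p$ counting queries.
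\end{proof}

\subsection{Learning and Prediction}

Let $\{c_w\}$ be a class of $\{0,1\}$-valued concepts of complexity $(p,\tau,\Delta)$. The losses $q_w(x,y)=\mathbf 1[c_w(x)\ne y]$ form a family of complexity $(p,\tau+1,\Delta)$. The empirical error $s_D(w)=q_w(D)$ is a score on $\R^p$. It is controlled by that family and is $(n(\tau+1),\Delta)$-tame.

\begin{theorem}\label{thm:learning}
Over a finite domain $\cX\subset\R^d$, the class has a proper agnostic learner with excess error $\alpha$ and sample complexity
\[
\tO\left(\frac{p^6L^{3.5}\log^*|\cX|}{\eps\alpha^2}\right).
\]
\end{theorem}
\begin{proof}
Theorem~\ref{thm:offline}, with $m=p$ and $T=\tO(p^2L)$, gives excess empirical error $\alpha/2$. By Fact~\ref{fact:components}, the class has VC dimension $\tO(pL)$. At this sample size, all empirical errors are therefore within $\alpha/4$ of the population errors with high probability.
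\end{proof}

\begin{theorem}\label{thm:prediction}
Over $\R^d$, there is an algorithm that labels $k$ adaptively chosen points so that all the labels agree with a single concept of excess empirical error at most $\alpha$, provided that
\[
n\ge\tO\big(\poly(p,L)\log^{5/2}k/(\eps\alpha)\big).
\]
For halfspaces, $\tO\big(d^3\log^{5/2}k/(\eps\alpha)\big)$ rows suffice.
\end{theorem}
\begin{proof}
Use Theorem~\ref{thm:online} with a single session. For each point $x$, ask the $2\tau$ questions $\pm P_i(\cdot,x)$, whose answers determine the label. Then $b=2\tau k$, and~\eqref{eq:T} gives
\[
T=\tO\big(p^2(L+\log k)+p^3\log\Delta\big).
\]
For halfspaces, $p=d+1$ and $\tau=\Delta=1$.
\end{proof}

\subsection{Running Time and Discussion}

Our results concern the number of rows. The algorithms optimize over semi-algebraic sets in dimension $m$, and the first also decomposes varieties. The known procedures for these tasks take time at least exponential in $m$. Private multiplicative weights likewise takes time exponential in the dimension of the data.

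Two questions about sample complexity remain open. The first is the right polynomial. Over a finite universe, private multiplicative weights has a much better dependence on $d$ and $\alpha$ than Theorem~\ref{thm:counting}, so our bounds improve on it only when $\log|\cX|$ is large or infinite. The second is whether Theorem~\ref{thm:counting} extends to every family of finite VC dimension. The corresponding extension of Theorem~\ref{thm:learning} is false~\cite{ST26}, but that does not settle the interactive case.

\begin{thebibliography}{KLNRS11}\small

\bibitem[ABMS20]{ABMS20} N.~Alon, A.~Beimel, S.~Moran, and U.~Stemmer. Closure properties for private classification and online prediction. In \emph{COLT}, 2020.

\bibitem[ALMM19]{ALMM19} N.~Alon, R.~Livni, M.~Malliaris, and S.~Moran. Private PAC learning implies finite Littlestone dimension. In \emph{STOC}, 2019.

\bibitem[BLR08]{BLR08} A.~Blum, K.~Ligett, and A.~Roth. A learning theory approach to non-interactive database privacy. In \emph{STOC}, 2008.

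\bibitem[BMNS19]{BMNS19} A.~Beimel, S.~Moran, K.~Nissim, and U.~Stemmer. Private center points and learning of halfspaces. In \emph{COLT}, 2019.

\bibitem[BNSV15]{BNSV15} M.~Bun, K.~Nissim, U.~Stemmer, and S.~Vadhan. Differentially private release and learning of threshold functions. In \emph{FOCS}, 2015.

\bibitem[BPR06]{BPR06} S.~Basu, R.~Pollack, and M.-F.~Roy. \emph{Algorithms in Real Algebraic Geometry}. Springer, second edition, 2006.

\bibitem[BSU17]{BSU17} M.~Bun, T.~Steinke, and J.~Ullman. Make up your mind: The price of online queries in differential privacy. In \emph{SODA}, 2017.

\bibitem[BUV14]{BUV14} M.~Bun, J.~Ullman, and S.~Vadhan. Fingerprinting codes and the price of approximate differential privacy. In \emph{STOC}, 2014.

\bibitem[CLNSS23]{CLNSS23} E.~Cohen, X.~Lyu, J.~Nelson, T.~Sarl\'os, and U.~Stemmer. Optimal differentially private learning of thresholds and quasi-concave optimization. In \emph{STOC}, 2023.

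\bibitem[CLNSS24]{CLNSS24} E.~Cohen, X.~Lyu, J.~Nelson, T.~Sarl\'os, and U.~Stemmer. Lower bounds for differential privacy under continual observation and online threshold queries. In \emph{COLT}, 2024.

\bibitem[DF18]{DF18} C.~Dwork and V.~Feldman. Privacy-preserving prediction. In \emph{COLT}, 2018.

\bibitem[DMNS06]{DMNS06} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.

\bibitem[DR14]{DR14} C.~Dwork and A.~Roth. The algorithmic foundations of differential privacy. \emph{Foundations and Trends in Theoretical Computer Science}, 9(3--4), 2014.

\bibitem[DRV10]{DRV10} C.~Dwork, G.~Rothblum, and S.~Vadhan. Boosting and differential privacy. In \emph{FOCS}, 2010.

\bibitem[FGV17]{FGV17} V.~Feldman, C.~Guzm\'an, and S.~Vempala. Statistical query algorithms for mean vector estimation and stochastic convex optimization. In \emph{SODA}, 2017.

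\bibitem[GGKM21]{GGKM21} B.~Ghazi, N.~Golowich, R.~Kumar, and P.~Manurangsi. Sample-efficient proper PAC learning with approximate differential privacy. In \emph{STOC}, 2021.

\bibitem[GJ95]{GJ95} P.~Goldberg and M.~Jerrum. Bounding the Vapnik--Chervonenkis dimension of concept classes parameterized by real numbers. \emph{Machine Learning}, 18, 1995.

\bibitem[Hei83]{Hei83} J.~Heintz. Definability and fast quantifier elimination in algebraically closed fields. \emph{Theoretical Computer Science}, 24, 1983.

\bibitem[HR10]{HR10} M.~Hardt and G.~Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. In \emph{FOCS}, 2010.

\bibitem[KLNRS11]{KLNRS11} S.~Kasiviswanathan, H.~Lee, K.~Nissim, S.~Raskhodnikova, and A.~Smith. What can we learn privately? \emph{SIAM Journal on Computing}, 40(3), 2011.

\bibitem[KT26]{KT26} D.~Karni and E.~Tsfadia. Private component-by-component learning. arXiv:2610.05102, 2026.

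\bibitem[NTY25]{NTY25} K.~Nissim, E.~Tsfadia, and C.~Yan. Differentially private quasi-concave optimization: Bypassing the lower bound and application to geometric problems. Preprint, 2025.

\bibitem[Ren92]{Ren92} J.~Renegar. On the computational complexity and geometry of the first-order theory of the reals, Parts I--III. \emph{Journal of Symbolic Computation}, 13(3), 1992.

\bibitem[ST26]{ST26} U.~Stemmer and E.~Tsfadia. Refuting the log-star conjecture for private learning. arXiv:2611.39890, 2026.

\bibitem[Ull15]{Ull15} J.~Ullman. Private multiplicative weights beyond linear queries. In \emph{PODS}, 2015. arXiv:1407.1571.

\bibitem[Yan26]{Yan26} C.~Yan. Private prediction via shrinkage. arXiv:2602.05219, 2026.

\end{thebibliography}
\end{document}
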